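\documentclass[]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\UU}{\operatorname{U}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\cent}{\operatorname{Cent}}
\newcommand{\norm}{\operatorname{Norm}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{The Burnside problem for 2-groups of homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Burnside problem for $2$-groups of homeomorphisms of compact manifolds: in every dimension, such a group is finite as soon as it is finitely generated. No smoothness, invariant measure or bound on the orders is assumed. We deduce that a $2$-group acts faithfully on the $n$-sphere if and only if it embeds into $\OO(n+1)$. We also show that a group of homeomorphisms of a compact manifold whose exponent divides $3\cdot 2^k$ is finite.
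\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{The Burnside problem for $2$-groups}
A group is {\it periodic} if all its elements have finite order, and it is a {\it $2$-group} if all these orders are powers of $2$. Finitely generated $2$-groups can be infinite (\cite{golod}, \cite{grigorchuk}), even when the orders are bounded (\cite{ivanov}, \cite{lysenok}). The Burnside problem for a compact manifold $M$ asks whether an infinite finitely generated periodic group can act faithfully on $M$ (see \cite{fisher}).

Most of the literature concerns surfaces. Guelman and Liousse showed that finitely generated periodic groups of homeomorphisms of closed orientable surfaces of genus at least two are finite (\cite{gl17}). They obtained the same conclusion for $2$-groups and for measure preserving groups on the two-dimensional torus (\cite{gl14}). On the sphere $S^2$, Conejeros treated $2$-groups under the additional assumption that the orders are bounded (\cite{conejeros}). Hurtado, Kocsard and Rodr\'iguez-Hertz treated groups of smooth area preserving diffeomorphisms of $S^2$, again with bounded orders (\cite{hkr}). Further results can be found in \cite{rebelosilva} and \cite{seo}.

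We settle the case of $2$-groups for all compact manifolds, and in fact for a larger class of manifolds.

\begin{definition}
A {\it manifold of finite type} is a connected topological manifold $M$, possibly with boundary, such that $H_*(M;\Z)$ is finitely generated.
\end{definition}

Compact connected manifolds and contractible manifolds are of finite type. Denote by $\Z(2^\infty)\subset\C^*$ the group of roots of unity whose order is a power of $2$.

\begin{definition}
A $2$-group is a {\it Chernikov group} if it has a normal subgroup of finite index isomorphic to $\Z(2^\infty)^d$ for some integer $d\geq 0$.
\end{definition}

The next two examples indicate what can be expected.

\begin{example}\label{chernikovacts}
Let $G$ be a Chernikov $2$-group. By inducing the diagonal representation of $\Z(2^\infty)^d$ to $G$, we obtain a faithful unitary representation of finite dimension. So $G$ acts faithfully on a sphere.
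\end{example}

\begin{example}
Every finitely generated group is the deck group of a connected covering of a closed surface. Without a finiteness assumption on the manifold, there is therefore no restriction on the finitely generated groups that can act.
\end{example}

\begin{theorem}\label{main}
Let $M$ be a manifold of finite type and $G\subset\Homeo(M)$ a $2$-group. Then $G$ is a Chernikov group. In particular, $G$ is virtually abelian and linear over $\C$, and if $G$ is finitely generated, then it is finite.
\end{theorem}

Thus every action of a finitely generated $2$-group on a compact manifold has finite image. For $M=S^2$, this removes the bound on the orders from the theorem of Conejeros. By Example \ref{chernikovacts}, the class of Chernikov groups cannot be replaced by a smaller one.

The proof is short and uses no dynamics. Its only topological ingredient is the bound of Mann and Su on the rank of elementary abelian groups acting on $M$ (Theorem \ref{mannsu}). Our observation is that this bound is enough, because of a theorem of Shunkov on abstract $2$-groups (Theorem \ref{rankthm}). We include a complete proof of the latter.

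\subsection{Spheres and Euclidean spaces}
On the following manifolds we can say exactly which $2$-groups occur.

\begin{theorem}\label{spheres}
Let $G$ be a $2$-group and $n\geq 1$.
\begin{enumerate}
\item $G$ acts faithfully by homeomorphisms on $S^n$ if and only if it is isomorphic to a subgroup of $\OO(n+1)$.
\item $G$ acts faithfully by homeomorphisms on $\R^n$ if and only if it is isomorphic to a subgroup of $\OO(n)$.
\item $G$ acts faithfully by holomorphic automorphisms on $\C^n$ if and only if it is isomorphic to a subgroup of $\UU(n)$.
\end{enumerate}
\end{theorem}

These are statements about abstract groups, and we do not claim that the actions are conjugate to linear ones. For finite groups, (1) and (2) follow from the work of Dotzel and Hamrick (\cite{dh}), and (3) is classical.

\subsection{Groups of finite exponent}
If the orders are bounded, the prime $2$ can be removed from the problem, up to a finite central subgroup.

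\begin{theorem}\label{exponent}
Let $M$ be a manifold of finite type and $G\subset\Homeo(M)$ a group of finite exponent $e$. Then one of the following is true:
\begin{enumerate}
\item $G$ is finite;
\item $G$ contains an infinite finitely generated subgroup $H$ with a finite central $2$-subgroup $Z$ such that $H/Z$ has odd exponent.
\end{enumerate}
If $e$ divides $3\cdot 2^k$ for some $k$, then $G$ is finite.
\end{theorem}

It is enough to test the last condition on finitely many words:

\begin{corollary}\label{local}
Let $M$ be a manifold of finite type, $d\geq 1$ and $e=3\cdot 2^k$. There exists an integer $L$ with the following property. If $f_1,\dots,f_d\in\Homeo(M)$ satisfy $w(f_1,\dots,f_d)^e=1$ for all group words $w$ of length at most $L$, then they generate a finite group.
\end{corollary}

\begin{remark}
Our results do not decide the Burnside problem for arbitrary periodic groups of homeomorphisms, not even on $S^2$. The method depends on the fact that two involutions in a periodic group generate a finite group. For large primes $p$, there are infinite finitely generated $p$-groups all of whose proper subgroups are cyclic (\cite{olshanskii}), and no bound on the rank excludes these.
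\end{remark}

\section{Preliminaries}

\subsection{The rank of finite transformation groups}
Let $p$ be a prime. We say that a group has {\it bounded $p$-rank} if there is an integer $r$ such that it contains no subgroup isomorphic to $(\Z/p\Z)^{r+1}$. The following theorem is due to Mann and Su. We refer to \cite{cmps} for a treatment that covers all manifolds of finite type.

\begin{theorem}[\cite{mannsu}]\label{mannsu}
If $M$ is a manifold of finite type, then $\Homeo(M)$ has bounded $p$-rank for every prime $p$.
\end{theorem}

\subsection{Locally finite groups}
A group is {\it locally finite} if its finitely generated subgroups are finite. This property is preserved by extensions, by increasing unions and by passing to an overgroup of finite index. By Zorn's lemma, each locally finite subgroup of a group lies in a maximal one. We use two classical results.

\begin{theorem}[{Chernikov, Blackburn; see \cite[Section 1.G]{kw}}]\label{blackburn}
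A locally finite $2$-group without infinite elementary abelian subgroups is a Chernikov group.
\end{theorem}

\begin{theorem}[Shunkov, \cite{shunkov72}]\label{involution}
A periodic group that contains an involution with finite centralizer is locally finite.
\end{theorem}

Theorem \ref{involution} is needed only in Section \ref{exponentsection}.

\subsection{Chernikov groups}
Subgroups and quotients of Chernikov $2$-groups are again Chernikov groups, and these groups are countable and locally finite. If $D$ is a Chernikov $2$-group, its subgroup $\Z(2^\infty)^d$ of finite index is its largest divisible subgroup. We denote it by $D^0$ and put $\dim D=d$. If $E\subset D$, then $E^0\subset D^0$, and $\dim E=\dim D$ holds if and only if $E$ has finite index in $D$.

For an abelian group $T$ we write $T[m]=\{t\in T\mid t^m=1\}$.

\begin{lemma}\label{chernikovfacts}
Let $D$ be a Chernikov $2$-group.
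\begin{enumerate}
\item Every proper subgroup $E$ of $D$ is properly contained in $\norm_D(E)$.
\item If $D^0[4]$ is central in $D$, then the elements $x\in D$ with $x^4=1$ generate a finite group.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A non-trivial Chernikov $2$-group has non-trivial center. This is well known if the group is finite. If $D$ is infinite, the finite $2$-group $D/D^0$ has a non-zero fixed vector in the $\F_2$-vector space $D^0[2]$. Now let $N$ be the largest normal subgroup of $D$ contained in $E$, and let $Z$ be the preimage of the center of $D/N$. Then $Z$ is normal and strictly larger than $N$, so $Z\not\subset E$. Since $[Z,E]\subset N$, the group $Z$ normalizes $E$.

(2) The automorphism group of $D^0$ is $\GL_d(\Z_2)$. The automorphisms that fix $D^0[4]$ pointwise form the kernel of the reduction modulo $4$, which is torsion-free. Hence $D^0$ is central in $D$. By Schur's theorem, the derived group of $D$ is finite. Let $B$ be the subgroup generated by the elements with $x^4=1$. Its abelianization is a Chernikov group of exponent dividing $4$, so it is finite. The derived group of $B$ is finite as well, and therefore $B$ is finite.
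\end{proof}

\subsection{Finite $2$-groups acting on spheres}
Here cohomology means \v{C}ech cohomology with coefficients in $\F_2$. Let $P$ be a finite $2$-group and let $m$ be a function from the set of subgroups of $P$ to the non-negative integers that is constant on conjugacy classes. It is a {\it Borel--Smith function} if the following conditions hold whenever $H$ is a normal subgroup of a subgroup $L\subset P$:
\begin{enumerate}
\item[(a)] If $L/H\simeq(\Z/2\Z)^2$ and $K_1,K_2,K_3$ are the groups strictly between $H$ and $L$, then $m(H)-m(L)=\sum_i(m(K_i)-m(L))$.
\item[(b)] If $L/H$ is cyclic of order $4$, respectively quaternion of order $8$, and $K/H$ is its subgroup of order $2$, then $m(H)-m(K)$ is divisible by $2$, respectively by $4$.
\end{enumerate}

\begin{theorem}[{\cite{dh}; see also \cite[Section III.5]{tomdieck}}]\label{dhthm}
Let $m$ be a Borel--Smith function on a finite $2$-group $P$ such that $m(H)\geq m(K)$ whenever $H\subset K$. There exists a real representation $V$ of $P$ with $\dim V^H=m(H)$ for all subgroups $H$.
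\end{theorem}

The following consequence is known. We recall the argument, since our actions are only continuous.

\begin{lemma}\label{finitecase}
Let $P\subset\Homeo(S^n)$ be a finite $2$-group, where $n\geq 1$. Then $P$ embeds into $\OO(n+1)$. If $P$ has a fixed point, then it has a second one, and $P$ embeds into $\OO(n)$.
\end{lemma}

\begin{proof}
By Smith theory, the fixed set of a subgroup $H\subset P$ has the cohomology of a sphere. We denote the dimension of this sphere by $m(H)-1$, so that $m(H)=0$ if the fixed set is empty. The function $m$ is constant on conjugacy classes, satisfies $m(H)\geq m(K)$ for $H\subset K$, and satisfies (a) by Borel's formula (see \cite{borel}).

To check (b), put $Q=L/H$, $X=(S^n)^H$, $Y=(S^n)^K$ and $\delta=m(H)-m(K)$. We may assume $\delta>0$. Every non-trivial subgroup of $Q$ contains $K/H$, so $Q$ acts freely on the finite-dimensional space $X\setminus Y$. Hence the equivariant cohomology $H^*_Q(X,Y)$ vanishes in large degrees. The space $H^*(X,Y)$ has dimension two, with generators in the degrees $m(K)$ and $m(K)+\delta-1$. Consider the spectral sequence
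\[
H^i(Q;H^j(X,Y))\Longrightarrow H^{i+j}_Q(X,Y).
\]
If $\delta=1$, it shows that the cohomology of $Q$ with values in a two-dimensional module vanishes in large degrees. This module is then free over $\F_2[Q]$, which is impossible because $|Q|\geq 4$. So $\delta\geq 2$, and the spectral sequence has two rows. The differential between them is multiplication by a class in $H^\delta(Q;\F_2)$. It is bijective in large degrees, so this class is not nilpotent. For $\Z/4\Z$ all classes of odd degree are nilpotent, and for the quaternion group all classes of degree not divisible by $4$ are nilpotent. This proves (b).

Let $V$ be the representation given by Theorem \ref{dhthm}. It has dimension $n+1$. For $g\neq 1$, the fixed set of $g$ is a proper closed subset of $S^n$, so its cohomology vanishes in degree $n$. Hence $V^g\neq V$, and $V$ is faithful.

If $(S^n)^P$ is not empty, it has more than one point, since a point is not a cohomology sphere. Moreover, $\dim V^P\geq 1$, and an invariant complement of a fixed line in $V$ is a faithful representation of dimension $n$.
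\end{proof}

\section{Proof of Theorem \ref{main}}
By Theorem \ref{mannsu}, it suffices to prove the following statement, which is contained in Shunkov's work \cite{shunkov70}.

\begin{theorem}[Shunkov]\label{rankthm}
A $2$-group of bounded $2$-rank is a Chernikov group.
\end{theorem}

The proof below uses the classical method of maximal intersections. We begin with the case in which the elements of small order are central.

\begin{lemma}\label{central}
Let $H$ be a $2$-group in which every element $x$ with $x^4=1$ is central. Then $H$ is locally finite.
\end{lemma}

\begin{proof}
Put $Z_k=\{x\in H\mid x^{2^k}=1\}$. The set $Z_1$ is a central subgroup. We claim that $H/Z_1$ satisfies the hypothesis of the lemma. Let $x\in H$ with $x^4\in Z_1$, let $g\in H$, and put $y=g^{-1}xg$ and $u=x^{-1}y$. Since $x^8=1$, the element $x^2$ is central. So $y^2=x^2$ and
\[
x^{-1}ux=x^{-2}yx=y^{-1}x=u^{-1}.
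\]
If $u^2\neq 1$, some power of $u$ has order $4$. This power is central and is inverted by $x$, which is absurd. Hence $u\in Z_1$, and the claim follows.

By induction, each $Z_k$ is a normal subgroup and $Z_{k+1}/Z_k$ is elementary abelian. So the groups $Z_k$ are locally finite, and so is their union $H$.
\end{proof}

For the rest of this section, let $G$ be a $2$-group without subgroups isomorphic to $(\Z/2\Z)^{r+1}$. By Theorem \ref{blackburn}, its locally finite subgroups are Chernikov groups. We assume that $G$ is not locally finite and derive a contradiction.

An abelian subgroup of $G$ of exponent dividing $4$ has at most $4^r$ elements. Among these subgroups, choose $A$ of maximal order such that
\[
H=\cent_G(A)
\]
is not locally finite. This is possible because the trivial group has this property. Note that $A$ is central in $H$.

We call an element $x\in H$ {\it marked} if $x^4=1$ and $x\notin A$, and we call a subgroup of $H$ {\it marked} if it contains a marked element. By Lemma \ref{central}, marked elements exist.

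\begin{lemma}\label{finitemarked}
If $B\subset H$ is a finite marked subgroup, then $\norm_H(B)$ is locally finite.
\end{lemma}

\begin{proof}
Let $x\in B$ be marked. The group $\langle A,x\rangle$ is abelian of exponent dividing $4$ and strictly contains $A$. By the choice of $A$, its centralizer in $G$, which is $\cent_H(x)$, is locally finite. This centralizer contains $\cent_H(B)$, which has finite index in $\norm_H(B)$.
\end{proof}

\begin{lemma}\label{characteristic}
Let $D\subset H$ be a locally finite marked subgroup. There exist finite subgroups $B\subset F\subset D$ such that $B$ is marked and
\[
\norm_H(E)\subset\norm_H(B)
\]
for every subgroup $E$ with $F\subset E\subset D$. In particular, $D$ normalizes $B$, and $\norm_H(D)$ is locally finite.
\end{lemma}

\begin{proof}
Put $T=D^0$ and $q=[D:T]$. We choose $B$ and $F$ in such a way that $B$ is characteristic in every such $E$.

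{\bf Case 1.} Assume that $T[4]\not\subset A$. Put $B=T[4]$ and $F=T[4q]$. The group $B$ is marked. All $q$-th powers of elements of $D$ lie in $T$, and $T$ is divisible. For $F\subset E\subset D$ we therefore have
\[
B=\{g^q\mid g\in E,\ g^{4q}=1\}.
\]

{\bf Case 2.} Assume that $T[4]\subset A$. Then $T[4]$ is central in $D$. By Lemma \ref{chernikovfacts}(2), the group $B=\langle g\in D\mid g^4=1\rangle$ is finite. It is marked because $D$ is. Put $F=B$. For $F\subset E\subset D$ we have $B=\langle g\in E\mid g^4=1\rangle$.

The last assertion follows by taking $E=D$ and applying Lemma \ref{finitemarked}.
\end{proof}

\begin{lemma}\label{uniqueness}
Let $S$ be a maximal locally finite subgroup of $H$. If $R\subset H$ is a locally finite subgroup such that $R\cap S$ is marked, then $R\subset S$.
\end{lemma}

\begin{proof}
Let $\mathcal{D}$ be the set of marked groups of the form $R\cap S$, where $R\subset H$ is locally finite and $R\not\subset S$. Assume that $\mathcal{D}$ is not empty. If $D=R\cap S\in\mathcal{D}$, then $D$ is a proper subgroup of $R$. By Lemma \ref{chernikovfacts}(1), some element of $R\setminus D$ normalizes $D$. Hence
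\begin{equation}\label{escape}
\norm_H(D)\not\subset S\qquad\text{for all }D\in\mathcal{D}.
\end{equation}

We first show that $\mathcal{D}$ has no maximal element. Let $D=R\cap S\in\mathcal{D}$. We have $D\neq S$, since otherwise $R$ would strictly contain $S$. The group $\norm_H(D)$ is locally finite by Lemma \ref{characteristic}, so \eqref{escape} implies that $\norm_H(D)\cap S$ belongs to $\mathcal{D}$. This group strictly contains $D$, by Lemma \ref{chernikovfacts}(1) applied to $S$.

The dimensions of the members of $\mathcal{D}$ are at most $r$. Choose $D_1\in\mathcal{D}$ of maximal dimension, and extend it to a strictly increasing sequence
\[
D_1\subsetneq D_2\subsetneq D_3\subsetneq\cdots
\]
in $\mathcal{D}$. Its union $D$ is a marked subgroup of $S$. Let $B\subset F\subset D$ be as in Lemma \ref{characteristic}, and put $N=\norm_H(B)$. The group $N$ is locally finite and contains $D$. For large $k$ we have $F\subset D_k$, so $N$ contains $\norm_H(D_k)$. By \eqref{escape}, $N\not\subset S$. Therefore $N\cap S$ is a member of $\mathcal{D}$ that contains $D$. But $D_1$ has infinite index in $D$, so
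\[
\dim(N\cap S)\geq\dim D>\dim D_1.
\]
This contradicts the choice of $D_1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{rankthm} and \ref{main}]
There is a marked element $x$ with $x^2\in A$. Indeed, if $y$ is marked and $y^2\notin A$, we take $x=y^2$. Let $S$ be a maximal locally finite subgroup of $H$ containing $x$, and let $g\in H$.

The group $R=\langle A,x,gxg^{-1}\rangle$ is finite, because $R/A$ is generated by two involutions whose product has finite order. Since $R\cap S$ contains $x$, Lemma \ref{uniqueness} gives $R\subset S$. So $gSg^{-1}\cap S$ contains the marked element $gxg^{-1}$, and a second application of Lemma \ref{uniqueness} gives $gSg^{-1}\subset S$. This shows that $S$ is normal in $H$.

For each $h\in H$, the group $S\langle h\rangle$ contains $S$ with finite index and is thus locally finite. By maximality, $h\in S$. Hence $H=S$ is locally finite, contrary to its definition. We conclude that $G$ is locally finite, and Theorem \ref{rankthm} follows from Theorem \ref{blackburn}.

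Together with Theorem \ref{mannsu}, this shows that every $2$-subgroup of $\Homeo(M)$ is a Chernikov group. Such a group is locally finite and virtually abelian, and it is linear by Example \ref{chernikovacts}.
\end{proof}

\section{Proof of Theorem \ref{spheres}}

\subsection{From finite subgroups to the whole group}
The next lemma is a simple case of Malcev's local method (\cite{malcev}). The same method is used in \cite{urech} to embed torsion subgroups of the plane Cremona group into algebraic groups.

\begin{lemma}\label{koenig}
Let $K$ be $\OO(m)$ or $\UU(m)$, and let $G$ be a countable locally finite group. If every finite subgroup of $G$ embeds into $K$, then $G$ embeds into $K$.
\end{lemma}

\begin{proof}
Write $G$ as the union of finite subgroups $P_1\subset P_2\subset\cdots$. Let $X_k$ be the set of $K$-conjugacy classes of injective homomorphisms $P_k\to K$. This set is not empty by assumption. It is finite, since $P_k$ has finitely many orthogonal or unitary representations of dimension $m$ up to equivalence.

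Restriction defines maps $X_{k+1}\to X_k$, and by K\"onig's lemma there is a compatible sequence of classes $c_k\in X_k$. Choose a representative $\rho_1$ of $c_1$. Given a representative $\rho_k$ of $c_k$, we can conjugate a representative of $c_{k+1}$ so that it extends $\rho_k$. The union of the homomorphisms obtained in this way is an embedding of $G$ into $K$.
\end{proof}

\subsection{Proof of Theorem \ref{spheres}}
The linear actions show that the three conditions are sufficient. Conversely, assume that $G$ acts faithfully on $S^n$, $\R^n$ or $\C^n$. By Theorem \ref{main}, $G$ is countable and locally finite. By Lemma \ref{koenig}, it is enough to embed each finite subgroup $P\subset G$ into the corresponding compact group.

In case (1), this is Lemma \ref{finitecase}. In case (2), we extend the action to the one-point compactification $S^n$ of $\R^n$. The point at infinity is fixed, so $P$ embeds into $\OO(n)$ by the same lemma.

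In case (3), the lemma applied to $S^{2n}=\C^n\cup\{\infty\}$ shows that $P$ fixes a point $z\in\C^n$. By Cartan's linearization theorem, the action near $z$ is conjugate to the action on the tangent space at $z$. The latter is therefore faithful, by the identity theorem. Hence $P$ embeds into $\GL_n(\C)$ and, being finite, into $\UU(n)$.
\qed

\section{Groups of finite exponent}\label{exponentsection}
Again we first prove a statement about abstract groups.

\begin{lemma}\label{abstractexponent}
Let $G$ be an infinite group of finite exponent $e$ that has bounded $p$-rank for every prime $p$. Then $G$ contains an infinite finitely generated subgroup $H$ with a finite central $2$-subgroup $Z$ such that $H/Z$ has odd exponent. Moreover, $e$ does not divide $3\cdot 2^k$ for any $k$.
\end{lemma}

\begin{proof}
Let $r$ bound the $p$-ranks for the primes dividing $e$. Let $Q\subset G$ be a finite $p$-group and $A$ a maximal abelian normal subgroup of $Q$. Then $|A|\leq e^r$. Since $A$ is its own centralizer in $Q$, the quotient $Q/A$ acts faithfully on $A$. So $|Q|$ is bounded in terms of $e$ and $r$. By Sylow's theorem, the finite subgroups of $G$ have bounded order. In particular, every locally finite subgroup of $G$ is finite.

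Choose a finite $2$-subgroup $P\subset G$ of maximal order such that $N=\norm_G(P)$ is infinite. The trivial group is a candidate, so $P$ exists. The group $N$ is not locally finite, and hence neither is $N/P$. Assume that $N/P$ contains an involution. By Theorem \ref{involution}, its centralizer in $N/P$ is infinite. The preimage in $N$ of the subgroup generated by this involution is then a $2$-group of order $2|P|$ with infinite normalizer, a contradiction. Therefore $N/P$ has odd exponent.

The group $\cent_G(P)$ has finite index in $N$. It is infinite, hence not locally finite, so it contains an infinite finitely generated subgroup $H$. The group $Z=H\cap P$ is central in $H$, and $H/Z$ embeds into $N/P$.

If $e$ divided $3\cdot 2^k$, the infinite finitely generated group $H/Z$ would have exponent $3$. This is impossible by Burnside's theorem (\cite{burnside}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}]
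Combine Theorem \ref{mannsu} and Lemma \ref{abstractexponent}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
Let $F_d$ be the free group of rank $d$. If the statement fails, there is for each $L$ a homomorphism $\varphi_L\colon F_d\to\Homeo(M)$ with infinite image such that $\varphi_L(w)^e=1$ for all words $w$ of length at most $L$. Fix a non-principal ultrafilter $\omega$ on the positive integers and put
\[
N=\{w\in F_d\mid \varphi_L(w)=1\text{ for $\omega$-almost all }L\}.
\]
This is a normal subgroup, and the exponent of $G=F_d/N$ divides $e$.

Let $E\subset G$ be a finite subgroup, and choose representatives of its elements in $F_d$. The multiplication table of $E$ and the fact that its elements are distinct amount to finitely many conditions of the form $w\in N$ or $w\notin N$. For $\omega$-almost all $L$, the same conditions hold with $\ker(\varphi_L)$ in place of $N$. So $E$ embeds into $\Homeo(M)$. By Theorem \ref{mannsu}, $G$ has bounded $p$-rank for all $p$, and Lemma \ref{abstractexponent} shows that $G$ is finite.

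It follows that $N$ is finitely generated. Hence $N\subset\ker(\varphi_L)$ for $\omega$-almost all $L$. For these $L$ the image of $\varphi_L$ is finite, a contradiction.
\end{proof}

\end{document}
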